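# Marked length spectrum rigidity in finite volume: $C^0$-local, and global under pinching

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finite-volume metric of pinched negative curvature is determined by its marked length spectrum among the metrics without conjugate points in a $C^0$-neighbourhood. The size of the neighbourhood depends only on the dimension $n$ and the pinching. Nothing is assumed about the shape of the cusps or the decay of the perturbation. If the curvature lies between $-(1+c/\sqrt n)^2$ and $-1$, where $c>0$ is an absolute constant, we prove global rigidity. Both results are new already for closed manifolds.

## 1. Introduction

For a complete Riemannian manifold $(M,g)$ and $\gamma\in\pi_1M$, let $L_g(\gamma)$ be the infimum of the lengths of closed curves freely homotopic to $\gamma$. The Burns–Katok conjecture [BK] asserts that, in negative curvature, the *marked length spectrum* $L_g$ determines $g$ up to isometry.

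### Known results

The conjecture holds for closed surfaces (Otal [Ot], Croke [Cr]) and for surfaces of finite area (Cao [Ca]). In dimension at least three it is open; see for instance [Hu]. Apart from the conformal case [Ka], the best results I know of are the following.

* **Locally symmetric $g_0$.** Global rigidity of closed manifolds is due to Hamenstädt [Ha], using Besson–Courtois–Gallot [BCG]. In finite volume, Peigné–Sambusetti [PS] prove it when $g$ is pinched and obeys the same upper curvature bound as $g_0$.
* **Closed manifolds.** Guillarmou–Lefeuvre [GL] prove rigidity in a $C^k$-neighbourhood of $g_0$, with $k$ large. Guedes Bonthonneau–Lefeuvre [BL2] lower this to $C^{3+\alpha}$. The neighbourhood depends on $g_0$.
* **Manifolds with cusps.** Guedes Bonthonneau–Lefeuvre [BL1, Theorem 1.1] prove local rigidity when the ends of $g_0$ are exact real hyperbolic cusps and $g-g_0$ is small in $y^{-\alpha}C^{3+\alpha}$. Here $y$ is the height in the cusps.

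It is also conjectured that $L_g\ge L_{g_0}$ implies $\operatorname{vol}g\ge\operatorname{vol}g_0$ [CK, Conjecture 3.13]. This is known for surfaces [CD, CS], for locally symmetric $g_0$ [BCG], and $C^k$-locally [GL].

### New results

Manifolds are connected and of dimension $n\ge2$. The metric $g_0$ is smooth, and $g$ is at least $C^3$. A metric is **$b$-pinched** if it is complete and $-b^2\le\sec\le-1$.

**Theorem 1.** *For all $n$ and $b\geq 1$ there is $\varepsilon=\varepsilon(n,b)>0$ with the following property. Let $(M^n,g_0)$ be $b$-pinched and of finite volume. Let $g$ be a metric on $M$ without conjugate points such that*
$$e^{-2\varepsilon}g_0\le g\le e^{2\varepsilon}g_0. \tag{1}$$
*If $L_g=L_{g_0}$, then there is an isometry $(M,g)\to(M,g_0)$ homotopic to the identity.*

This contains [BL1, Theorem 1.1]. The metric $g_0$ there is $b$-pinched after rescaling. The metric $g$ is $C^2$-close to it, so it is negatively curved and satisfies (1). Both spectra vanish on the classes that contain no closed geodesic.

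Theorem 1 allows arbitrary pinched cusps, for example complex hyperbolic ones. It requires no decay and no bounds on the derivatives of $g-g_0$. Moreover, $\varepsilon$ is independent of the volume, the injectivity radius and the derivatives of the curvature.

**Theorem 2.** *There is an absolute constant $c>0$ with the following property. Let $(M^n,g_0)$ be $b$-pinched and of finite volume, with $b\le1+c/\sqrt n$. Let $(N^n,g)$ be complete and of finite volume. Assume either that $\sup\sec_g<0$, or that $M$ and $N$ are closed and $g$ has no conjugate points. Then every isomorphism $\pi_1N\to\pi_1M$ that identifies $L_g$ with $L_{g_0}$ is induced by an isometry.*

Here $g$ need not be close to $g_0$. After rescaling, the theorem covers every $g_0$ in a $C^2$-neighbourhood of a finite-volume hyperbolic metric. In each dimension $n\ge4$ it also covers sufficiently pinched Gromov–Thurston manifolds [GT], which carry no hyperbolic metric.

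**Theorem 3.** *Let $(M^n,g_0)$ be closed and $b$-pinched, and let $g$ be any metric on $M$ with $L_g\ge L_{g_0}$. Assume either that $b\le1+c/\sqrt n$, or that (1) holds with $\varepsilon$ small enough in terms of $g_0$. Then $\operatorname{vol}g\ge\operatorname{vol}g_0$, with equality only if $g$ is isometric to $g_0$.*

**Corollary 4.** *On a closed manifold of dimension at least three, the $b$-pinched metrics with a given marked length spectrum form finitely many isometry classes.*

In [GL], finiteness requires bounds on all derivatives of the curvature. We do not settle the full Burns–Katok conjecture, and we do not prove stability estimates like those of [GL, BL1, BL2].

### The main tool

Write $|A|$ for the Hilbert–Schmidt norm. Given $b\ge1$ and $\delta>0$, define positive numbers $r_0,\rho,R$ by
$$\cosh r_0=e^\delta,\qquad \rho=\frac{5\sinh(br_0)}{b},\qquad \cosh R=e^{\delta+2\rho}.$$

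**Theorem 5.** *Let $X^n$ be simply connected and $b$-pinched, let $Y^n$ be a Riemannian manifold, and let a group $\Gamma$ act isometrically on both. Let $\phi:Y\to X$ be continuous and equivariant, with*
$$d(\phi y,\phi y')\le d(y,y')+\delta\qquad\text{for all }y,y'\in Y. \tag{2}$$
*Suppose that*
$$(b-1)(2+R)\sinh(bR)\le\frac1{5\sqrt n}. \tag{3}$$
*Then there is an equivariant Lipschitz map $P:Y\to X$ with $|dP|^2\le n$ almost everywhere.*

Condition (3) holds in two cases.

* **(A)** The pinching $b$ is arbitrary and $\delta=\delta(n,b)$ is small. Indeed, $R\to0$ as $\delta\to0$.
* **(B)** We have $\delta=\log2$ and $b\le1+c/\sqrt n$. Indeed, for this $\delta$ the quantity $(2+R)\sinh(bR)$ is bounded on $1\le b\le2$. This defines $c$.

The idea of averaging Lipschitz extensions of linear functions and estimating a trace comes from Burago and Ivanov [BI1, BI2]. They also treat boundary rigidity of almost hyperbolic regions [BI3]. We replace linear functions by signed distances to the hypersurfaces $\exp_x(v^\perp)$. As in the barycentre method [BCG], the point $P(y)$ is the zero of a vector field.

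## 2. Proof of Theorem 5

All integrals over unit spheres use the rotation-invariant probability measure $dv$. For a unit vector $v$, write $m^\perp=m-\langle m,v\rangle v$. Put $\theta=1/(150n)$ and
$$\mathcal C_v=\bigl\{m:\ |m^\perp|^2\le\theta\min(1,\langle m,v\rangle-1)\bigr\}.$$
This set is closed and convex, and its elements satisfy $\langle m,v\rangle\ge1$.

### 2.1. An inequality on the sphere

For a linear map $A$ between Euclidean $n$-spaces, put
$$F(A)=\int|A^*v|\,dv,\qquad \sigma(A)=\Bigl(\int|A^*v|^2dv\Bigr)^{1/2}=\frac{|A|}{\sqrt n}.$$

**Lemma 6.** *Let $v\mapsto m(v)\in\mathcal C_v$ be bounded and measurable. For every vector $e$ and every $A$,*
$$n\int\langle m,e\rangle\langle v,e\rangle\,dv\ge\tfrac12|e|^2,\qquad \int\langle m,AA^*v\rangle\,dv\ge\sigma(A)F(A).$$

*Proof.* We have $n\int\langle v,e\rangle^2=|e|^2$ and $|m^\perp|\le\sqrt\theta$. So the first expression is at least $(1-\sqrt{n\theta})|e|^2\geq \frac12|e|^2$.

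For the second, normalize $\sigma(A)=1$. Put
$$G=AA^*,\qquad a(v)=|A^*v|,\qquad V=\int(a-1)^2=2-2F(A).$$
The matrix $G_0=G-I$ is traceless, so $u=a^2-1=\langle G_0v,v\rangle$ is a spherical harmonic with eigenvalue $2n$. Its gradient is $2(Gv)^\perp$. Hence $\int|(Gv)^\perp|^2=\frac n2\int u^2$.

If $\omega$ is a standard Gaussian vector and $Q=\langle G_0\omega,\omega\rangle$, then
$$\mathbb EQ^2=2\operatorname{tr}G_0^2,\qquad \mathbb EQ^4=12(\operatorname{tr}G_0^2)^2+48\operatorname{tr}G_0^4\le15(\mathbb EQ^2)^2.$$
Polar coordinates and $\mathbb E|\omega|^8\ge(\mathbb E|\omega|^4)^2$ give $\int u^4\le15(\int u^2)^2$. By Hölder's inequality and Cauchy–Schwarz,
$$\int u^2\le15\Bigl(\int|u|\Bigr)^2\le15V\int(a+1)^2\le60V.$$
Thus $\int|(Gv)^\perp|^2\le30nV$.

Let $\chi=\min(1,\langle m,v\rangle-1)\in[0,1]$. Since $a^2+\frac14(a-1)^2\ge\frac15$, we have $\chi a^2\ge\frac\chi5-\frac14(a-1)^2$. Therefore
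$$\begin{aligned}\langle m,Gv\rangle&\ge a^2+\chi a^2-\sqrt{\theta\chi}\,|(Gv)^\perp|\\&\ge a^2-\tfrac14(a-1)^2-\tfrac{5\theta}4|(Gv)^\perp|^2.\end{aligned}$$
The integral of the right side is at least $1-V/4-V/4=F(A)$. ∎

### 2.2. Walls

For $(x,v)$ in the unit tangent bundle $SX$, define
$$\ell_{x,v}(z)=\langle\exp_x^{-1}z,v\rangle,\qquad \Sigma_{x,v}=\{\ell_{x,v}=0\}=\exp_x(v^\perp).$$
Let $s_{x,v}(z)$ be the distance from $z$ to $\Sigma_{x,v}$, taken with the sign of $\ell_{x,v}(z)$. It is $1$-Lipschitz in $z$.

For a function $f$ on $SX$, let $\nabla^Hf\in T_xX$ be its gradient in $x$, with $v$ moved by parallel transport. Let $\nabla^Vf$ be its gradient along the sphere $S_xX$.

**Lemma 7.** *Fix $z\in X$. The function $f(x,v)=s_{x,v}(z)$ is locally Lipschitz. Let $p$ be a point of $\Sigma_{x,v}$ nearest to $z$, and let $r=d(x,p)$. Then*
$$\cosh r\le e^{\,d(x,z)-|f(x,v)|}. \tag{4}$$
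*For almost every $(x,v)$, with $m=-\nabla^Hf$,*
$$\begin{gathered}\langle m,v\rangle\ge\cosh r,\qquad |m|\le\cosh br,\\ |m^\perp|\le\frac{b-1}3\,r\sinh br,\qquad|\nabla^Vf|\le\frac{\sinh br}b.\end{gathered} \tag{5}$$

*Proof.* The segment $[x,p]$ lies in $\Sigma_{x,v}$, so it is orthogonal to $[p,z]$. Comparison with the hyperbolic plane gives $\cosh d(x,z)\ge\cosh r\cosh|f|$, which implies (4).

In particular $r\le d(x,z)$. So, locally, $|f|$ is the minimum of the uniformly Lipschitz family $d(z,\exp_x\zeta)$, where $\zeta\perp v$ is bounded. As $f$ changes sign only where it vanishes, it is locally Lipschitz. Its zero set has measure zero.

Suppose $f$ is differentiable and nonzero at $(x,v)$. Take a smooth curve $(x_t,v_t)$ through $(x,v)$ and a smooth curve $p_t\in\Sigma_{x_t,v_t}$ with $p_0=p$. Then $|f(x_t,v_t)|\le d(z,p_t)$, with equality at $t=0$. So the two derivatives agree there.

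Put $\lambda=1/|\nabla\ell_{x,v}(p)|$. The segment $[p,z]$ leaves $p$ in the direction $\operatorname{sign}(f)\,\lambda\nabla\ell_{x,v}(p)$. The first variation formula and the identity $\ell_{x_t,v_t}(p_t)=0$ give
$$\dot f=-\lambda\langle\nabla\ell_{x,v}(p),\dot p\rangle=\lambda\,\partial_t|_{t=0}\,\ell_{x_t,v_t}(p).$$
Let $\zeta=\exp_x^{-1}p$, and let $H$ be the Hessian of $\frac12d(\cdot,p)^2$ at $x$. Since $\zeta$ is minus the gradient of this function, we obtain
$$m=\lambda Hv,\qquad\nabla^Vf=\lambda\zeta.$$

If $r=0$, then $m=v$ and (5) is clear. Otherwise $v\in\zeta^\perp$, and $H$ preserves $\zeta^\perp$. The Gauss lemma and the Rauch and Hessian comparison theorems give
$$\frac{\sinh r}r\le\lambda\le\frac{\sinh br}{br},\qquad r\coth r\le H|_{\zeta^\perp}\le br\coth br.$$
These prove all of (5) except the bound on $m^\perp$. For that, note that $|(Hv)^\perp|$ is at most half the length of the above spectral interval. Since $(s\coth s)'\le2s/3$ for $s\geq0$,
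$$|m^\perp|\le\frac{\sinh br}{br}\cdot\frac{(b^2-1)r^2}6\le\frac{b-1}3\,r\sinh br.\qquad∎$$

For $r\le R$ we have $r^2\le(2+R)^2\min(1,\cosh r-1)$. By (3) and (5),
$$|m^\perp|^2\le\frac1{225n}\min(1,\langle m,v\rangle-1).$$
Consequently,
$$r\le R\quad\Longrightarrow\quad m\in\mathcal C_v. \tag{6}$$

### 2.3. Transferring the walls to $Y$

For $(x,v)\in SX$ and $y\in Y$, define
$$h(x,v,y)=\sup_{q\in Y}\bigl[s_{x,v}(\phi q)-d(q,y)\bigr].$$
By (2), $s_{x,v}(\phi y)\le h\le s_{x,v}(\phi y)+\delta$. The function $h$ is $\Gamma$-invariant and $1$-Lipschitz in $y$.

**Lemma 8.** *The function $h$ is locally Lipschitz. Fix $y\in Y$ and $t>0$, and define $R_t>0$ by $\cosh R_t=e^{\delta+2t}$. For almost every $(x,v)$ with $d(x,\phi y)<t$, we have $|\nabla^Vh|\le\sinh(bR_t)/b$. If $t\le\rho$, then also $-\nabla^Hh\in\mathcal C_v$.*

*Proof.* Choose a dense sequence $q_0=y,q_1,\dots$ in $Y$. Put
$$f_j(x,v)=s_{x,v}(\phi q_j)-d(q_j,y),\qquad h_k=\max_{j\le k}f_j.$$
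Almost everywhere, $dh_k=df_j$ for an index $j$ attaining the maximum. For this index $f_j\ge f_0\ge-d(x,\phi y)$. By (2),
$$d(x,\phi q_j)\le d(x,\phi y)+d(y,q_j)+\delta\le s_{x,v}(\phi q_j)+2d(x,\phi y)+\delta.$$
By (4), applied to $z=\phi q_j$, we have $r\le R_t$ whenever $d(x,\phi y)<t$.

Now (5) and (6) show that each $h_k$ satisfies the asserted bounds, and that $|\nabla^Hh_k|\le\cosh(bR_t)$. The $h_k$ increase to $h(\cdot,\cdot,y)$, so their gradients converge weakly in $L^2_{\rm loc}$. Closed convex pointwise constraints pass to weak limits. Finally, the Lipschitz bounds are locally uniform in $y$, so $h$ is jointly locally Lipschitz. ∎

On the open set $\Omega=\{(x,y):d(x,\phi y)<\rho\}$, define
$$\Phi(x,y)=n\int_{S_xX}h(x,v,y)\,v\,dv\ \in T_xX.$$
This field is equivariant, locally Lipschitz, and $n$-Lipschitz in $y$.

Parallel transport preserves $dv$. By Fubini and dominated convergence, we may differentiate under the integral at almost every point of $\Omega$. With $B=-\nabla_x\Phi$ and $W=d_y\Phi$, this gives
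$$Be=n\int\langle m(v),e\rangle\,v\,dv,\qquad W\eta=n\int\langle w(v),\eta\rangle\,v\,dv.$$
Here $m(v)=-\nabla^Hh\in\mathcal C_v$, and $w(v)=\nabla_yh$ has norm at most $1$.

For any linear map $A:T_yY\to T_xX$,
$$\operatorname{tr}(A^*BA)=n\int\langle m,AA^*v\rangle\,dv,\qquad\operatorname{tr}(A^*W)=n\int\langle w,A^*v\rangle\,dv\le nF(A).$$
Lemma 6 therefore gives, almost everywhere on $\Omega$ and for all $e$ and $A$,
$$\langle Be,e\rangle\ge\tfrac12|e|^2, \tag{7}$$
$$\operatorname{tr}\bigl(A^*(W-BA)\bigr)\le nF(A)\bigl(1-\sigma(A)\bigr). \tag{8}$$

### 2.4. The map $P$

Fix $y$. Let $\alpha:[0,l]\to X$ be a unit-speed geodesic in the open ball of radius $\rho$ about $\phi y$. Integrating (7) gives
$$\langle\Phi(\alpha(l),y),\dot\alpha(l)\rangle-\langle\Phi(\alpha(0),y),\dot\alpha(0)\rangle\le-l/2. \tag{9}$$
This holds for almost every $(y,\alpha)$ by Fubini, and for all of them by continuity.

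Linear functions on the sphere have eigenvalue $n-1$. So integration by parts gives $\Phi=\frac n{n-1}\int\nabla^Vh\,dv$. Letting $t\to0$ in Lemma 8 and using the continuity of $\Phi$, we get
$$|\Phi(\phi y,y)|\le2\sinh(br_0)/b=2\rho/5.$$
By (9), $\Phi(\cdot,y)$ points strictly inward on every sphere about $\phi y$ with radius in $(4\rho/5,\rho)$. By Brouwer's theorem it has a zero $P(y)$, and $d(P(y),\phi y)\le4\rho/5$. Balls are convex, so (9) shows that this is the only zero in the ball of radius $\rho$. Hence $P$ is equivariant.

If $y'$ is close to $y$, then $(P(y),y')\in\Omega$, and (9) gives
$$\tfrac12d(P(y),P(y'))\le|\Phi(P(y),y')|\le n\,d(y,y').$$
So $P$ is locally, and hence globally, $2n$-Lipschitz.

### 2.5. The bound on $dP$

Formally, differentiating $\Phi(P(y),y)=0$ gives $W=B\,dP$, and (8) finishes the proof. The graph of $P$ is a null set in $\Omega$, so we justify this by averaging.

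Let $P$ be differentiable at $y_0$, with $A=dP(y_0)\ne0$. Use normal coordinates at $y_0$ and $P(y_0)$, and regard $A$ as a constant matrix. For small $\xi,\eta\in\mathbb R^n$, put
$$Z_\xi(\eta)=A^*\Phi(\xi+A\eta,\eta).$$
At the origin the metrics are Euclidean and the Christoffel symbols vanish. Also, $B$ and $W$ are locally bounded. By (8) and Fubini, for almost every $\xi$ with $|\xi|<s$,
$$\operatorname{div}Z_\xi\le nF(A)(1-\sigma(A))+o(1)\qquad\text{a.e. on }\{|\eta|<s\},$$
where $o(1)\to0$ uniformly as $s\to0$.

Apply the divergence theorem and let $\xi\to0$. The flux of $Z_0$ out of $\{|\eta|<s\}$, divided by the volume of this ball, obeys the same upper bound.

On the other hand, $\Phi(P(\eta),\eta)=0$ and $P(\eta)=A\eta+o(|\eta|)$, so $Z_0(\eta)=o(|\eta|)$. The normalized flux therefore tends to $0$. Hence $F(A)(1-\sigma(A))\ge0$, that is, $|A|^2\le n$. This proves Theorem 5. ∎

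## 3. From lengths to distances

In this section $X$ is the universal cover of a $b$-pinched manifold $(M,g_0)$ of finite volume. The space $Y$ is the universal cover of a complete manifold with metric $g$ and the same fundamental group $\Gamma$. Fix $o\in X$ and $o'\in Y$.

Let $\tau_X(\gamma)=\lim_k d(o,\gamma^ko)/k$, and define $\tau_Y$ likewise. We have $\tau_X(\gamma)=\lim_kL_{g_0}(\gamma^k)/k$, and similarly for $Y$. So an inequality or equality between $L_g$ and $L_{g_0}$ passes to $\tau_Y$ and $\tau_X$.

We use two standard consequences of $\sec\le-1$. Along unit-speed geodesics of $X$, the functions $\cosh d(\cdot,z)$ and $\sinh d(\cdot,I)$ satisfy $u''\ge u$ in the sense of distributions. Here $z$ is a point and $I$ is a geodesic segment. By the maximum principle, for $x\in[x_-,x_+]$,
$$u(x)\le e^{-d(x,x_-)}u(x_-)+e^{-d(x,x_+)}u(x_+). \tag{10}$$

### 3.1. Chains

Write $(p|q)_z=\frac12\bigl(d(p,z)+d(z,q)-d(p,q)\bigr)$. A geodesic space is $\kappa$-hyperbolic if
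$$(p|q)_z\ge\min\{(p|w)_z,(w|q)_z\}-\kappa$$
for all points. The space $X$ is $\kappa$-hyperbolic with an absolute constant $\kappa$.

A **$K$-chain** is a sequence $(x_i)_{i\ge0}$ with $(x_{i-1}|x_{i+1})_{x_i}\le K$ and $d(x_i,x_{i+1})>2K+2\kappa$. It satisfies
$$(x_0|x_{i+1})_{x_i}\le K+\kappa. \tag{11}$$
Indeed, if (11) holds for $i-1$, then $(x_0|x_{i-1})_{x_i}>K+\kappa$, and hyperbolicity gives (11) for $i$.

If the chain is periodic, meaning $x_{i+k}=\gamma x_i$ for all $i$, then summing (11) gives
$$\tau(\gamma)\ge\sum_{i<k}\bigl(d(x_i,x_{i+1})-2K-2\kappa\bigr). \tag{12}$$

The next lemma is a standard form of an idea of Abels–Margulis–Soifer [AMS].

**Lemma 9.** *Let $\Gamma$ act isometrically on a $\kappa$-hyperbolic geodesic space with base point $o$. Suppose that the orbit map of some free subgroup $\langle a_1,a_2,a_3\rangle$ of rank three is a quasi-isometric embedding. Then there are $K$ and $f_1,f_2,f_3\in\Gamma$ with the following property. Whenever $d(o,\gamma o)>2K+2\kappa$, the sequence*
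$$o,\ \gamma o,\ \gamma fo,\ \gamma f\gamma o,\ (\gamma f)^2o,\ \dots$$
*is a $K$-chain for some $f\in\{f_1,f_2,f_3\}$.*

*Proof.* By the Morse lemma, $(a_i^ko|a_j^ko)_o\le K_0$ for some $K_0$, all $i\ne j$ and all $k\in\mathbb Z$. Put $K=K_0+\kappa$. Take $f_i=a_i^k$, with $k$ so large that $d(o,f_io)>2K+2\kappa$.

By hyperbolicity, at most one index has $(\gamma^{-1}o|f_io)_o>K$, and at most one has $(\gamma o|f_i^{-1}o)_o>K$. Any remaining index works. ∎

The lemma applies to $X$, because $\Gamma$ is non-elementary and so contains Schottky subgroups.

### 3.2. Arbitrary $g$

**Proposition 10.** *Suppose $L_g\ge L_{g_0}$.*

1. *There is $C$ with $d(o,\gamma o)\le d(o',\gamma o')+C$ for all $\gamma\in\Gamma$.*
2. *There is a continuous equivariant map $\phi:Y\to X$ satisfying (2) with $\delta=\log2$.*
3. *If $L_g=L_{g_0}$ and $Y$ is Gromov hyperbolic, then there is $C'$ with*
$$d(o',\gamma o')\le d(o,\gamma o)+C'\qquad\text{for all }\gamma\in\Gamma. \tag{13}$$

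*Proof.* For part 1 we may assume that $d(o,\gamma o)$ is large. Lemma 9 and (12) give
$$d(o,\gamma o)-4K-4\kappa\le\tau_X(\gamma f)\le\tau_Y(\gamma f)\le d(o',\gamma o')+\max_id(o',f_io').$$

By part 1, a Schottky subgroup for $X$ is also quasi-isometrically embedded in $Y$. So part 3 follows by exchanging $X$ and $Y$.

For part 2 we adapt the circumcentre construction of Biswas [Bi]. Define
$$U_y(p)=\sup_{\gamma\in\Gamma}\ e^{-d(y,\gamma o')}\cosh d(p,\gamma o).$$
By part 1 this is finite. It is positive, continuous and proper in $p$, and it satisfies $u''\ge u$ along geodesics. If $\phi y$ is a minimum point, it follows that
$$U_y(p)\ge U_y(\phi y)\cosh d(p,\phi y).$$
So the minimum point is unique, and $\phi$ is equivariant. Moreover,
$$U_y(\phi y)\cosh d(\phi y,\phi y')\le U_y(\phi y')\le e^{d(y,y')}U_{y'}(\phi y').$$
Multiplying by the same inequality with $y$ and $y'$ exchanged gives $\cosh d(\phi y,\phi y')\le e^{d(y,y')}$. This implies both continuity and (2). ∎

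### 3.3. Metrics that are $C^0$-close

Now let $g$ be a metric on $M$ satisfying (1), with $\varepsilon$ below a small absolute constant. Then $X$ and $Y$ are the same manifold. Denote their distances by $d$ and $d_1$, and put $D=d-d_1$, so that $|D|\le2\varepsilon d$. Segments, angles and Gromov products refer to $d$. Implied constants are absolute unless indicated.

**Lemma 11.** *If $(p|q)_z\le K$, then $D(p,q)=D(p,z)+D(z,q)+O_K(\sqrt\varepsilon)$.*

*Proof. Step 1: $z\in[p,q]$.* Let $\alpha:[0,l]\to Y$ be a unit-speed $d_1$-minimizing geodesic from $p$ to $q$. Let $f=d(\cdot,[p,q])$, and let $\mu=f(\alpha(t_0))$ be the maximum of $f\circ\alpha$. Put
$$x_-=\alpha(\max(0,t_0-1)),\qquad x_+=\alpha(\min(l,t_0+1)).$$
The triangle with vertices $x_-,\alpha(t_0),x_+$ has bounded sides, and $(x_-|x_+)_{\alpha(t_0)}=O(\varepsilon)$. By Euclidean comparison, $\alpha(t_0)$ is within $O(\sqrt\varepsilon)$ of some $x\in[x_-,x_+]$.

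Apply (10) to $u=\sinh f$. For each sign, either $f(x_\pm)=0$ or $d(x,x_\pm)\ge1-O(\sqrt\varepsilon)$. Since $2/e<4/5$, we get
$$\sinh\mu-O(\sqrt\varepsilon)\cosh\mu\le\sinh f(x)\le\tfrac45\sinh\mu.$$
Hence $\mu=O(\sqrt\varepsilon)$.

The nearest-point projection of $\alpha$ to $[p,q]$ is onto, so $z$ is within $\mu$ of $\alpha$. Therefore $d_1(p,z)+d_1(z,q)=d_1(p,q)+O(\sqrt\varepsilon)$, as required.

*Step 2: general $z$.* By hyperbolicity, there is $z'\in[p,q]$ with $d(z,z')=O_K(1)$. By Step 1 and the symmetry between $p$ and $q$, it suffices to show that
$$D(z,q)-D(z',q)=O_K(\sqrt\varepsilon).$$
Put $T=\log(1/\varepsilon)$. If $d(z,q)\le T$, this follows from $|D|\le2\varepsilon d$.

Otherwise take $w\in[z,q]$ with $d(z,w)=T$. Apply (10) to $\sinh d(\cdot,[z',q])$. It gives $w'\in[z',q]$ with $d(w,w')=O_K(\varepsilon)$. By Step 1 and $|D|\le2\varepsilon d$,
$$D(z,q)=D(w,q)+O(\sqrt\varepsilon),\qquad D(z',q)=D(w',q)+O_K(\sqrt\varepsilon).$$
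Finally, $D(w,q)-D(w',q)=O_K(\varepsilon)$. ∎

Consider a $K$-chain in $X$ with $x_{i+k}=\gamma x_i$. By (11) and Lemma 11,
$$D(x_0,x_{i+1})=D(x_0,x_i)+D(x_i,x_{i+1})+O_K(\sqrt\varepsilon).$$
Sum over $j$ periods, divide by $j$, and let $j\to\infty$. This gives
$$\sum_{i<k}D(x_i,x_{i+1})=\tau_X(\gamma)-\tau_Y(\gamma)+O_K(k\sqrt\varepsilon). \tag{14}$$

**Proposition 12.**

1. *If $L_g=L_{g_0}$, then $|D|\le C\sqrt\varepsilon$, where $C$ is an absolute constant.*
2. *If $M$ is closed and $L_g\ge L_{g_0}$, then $D\le C(g_0)\sqrt\varepsilon$.*

*Proof.* Part 1 is a finite version of the usual recovery of cross-ratios from lengths; compare [PS, §3].

There is an absolute constant $K$ such that $(p|q)_z\le K$ whenever $\angle_z(p,q)\ge\pi/3$. Fix $p,q\in X$. We may assume $d(p,q)>2K+2\kappa$, since otherwise $D(p,q)=O(\varepsilon)$.

Let $v$ be a unit vector at $p$ orthogonal to $[p,q]$. The volume is finite, so by Poincaré recurrence the image of $v$ in $SM$ is nonwandering. Hence there are $\alpha_j\in\Gamma$ such that $\alpha_jp$ and $\alpha_j^{-1}p$ converge to the two endpoints of the geodesic tangent to $v$.

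Take $\alpha=\alpha_j$ with $j$ large. Then $d(p,\alpha p)>2K+2\kappa$, and the directions at $p$ towards $q$, $\alpha p$ and $\alpha^{-1}p$ make pairwise angles at least $\pi/3$. Choose $\beta\in\Gamma$ in the same way at $q$.

The following are then periodic $K$-chains, for the elements $\alpha$, $\beta$ and $\alpha\beta$ respectively:
$$(\alpha^ip)_{i\geq 0},\qquad(\beta^iq)_{i\geq 0},\qquad p,\ \alpha p,\ \alpha q,\ \alpha\beta q,\ \alpha\beta p,\ \dots$$
Their periods are $1$, $1$ and $4$. By (14), each of
$$D(p,\alpha p),\qquad D(q,\beta q),\qquad D(p,\alpha p)+D(q,\beta q)+2D(p,q)$$
is $O(\sqrt\varepsilon)$. This proves part 1.

In part 2, constants may depend on $g_0$. Apply (14) to the chains of Lemma 9. Since $\tau_X\le\tau_Y$ and $D(o,f_io)=O(\varepsilon)$, we get $D(o,\gamma o)\le C\sqrt\varepsilon$. For the short elements excluded in Lemma 9, this bound is trivial. By Lemma 11, moving an argument of $D$ a bounded distance changes $D$ by $O(\sqrt\varepsilon)$. Cocompactness finishes the proof. ∎

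## 4. Proofs of the main results

The first half of the next proof is the comparison between energy and intersection of Croke–Fathi [CF].

**Proposition 13.** *Let $X,Y,\Gamma$ be as in Section 3, with $\dim Y=n$. Suppose that $N=Y/\Gamma$ has finite volume and no conjugate points, and that (13) holds. Then every equivariant Lipschitz map $P:Y\to X$ with $|dP|^2\le n$ almost everywhere is an isometry.*

*Proof.* Let $\varphi_t$ be the geodesic flow on $SN$, with its Liouville probability measure. For $w\in SN$, let $c_w$ be a lift to $Y$ of the corresponding geodesic. It is globally minimizing, because there are no conjugate points. By equivariance,
$$\Delta_T(w)=T-d\bigl(Pc_w(0),Pc_w(T)\bigr)$$
is a well-defined continuous function on $SN$.

For almost every $w$, recurrence gives $T_j\to\infty$ and $\gamma_j\in\Gamma$ with $d(c_w(T_j),\gamma_jc_w(0))\le1$. By (13),
$$d\bigl(Pc_w(0),Pc_w(T_j)\bigr)\ge d(o,\gamma_jo)-O_w(1)\ge T_j-O_w(1).$$
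Thus
$$\liminf_{T\to\infty}\Delta_T(w)<\infty\qquad\text{for almost every }w. \tag{15}$$

Put $\psi(w)=|dP(w)|$. For almost every $w$, the curve $P\circ c_w|_{[0,T]}$ has length $\int_0^T\psi(\varphi_tw)\,dt$. By (15) and Birkhoff's theorem, $\int\psi\ge1$. The bound $|dP|^2\le n$ gives $\int\psi^2\le1$. Hence $\psi=1$ almost everywhere, and $P$ is $1$-Lipschitz.

It follows that $\Delta_T\ge0$. The triangle inequality gives
$$\Delta_{T+T'}(w)\ge\Delta_T(w)+\Delta_{T'}(\varphi_Tw).$$
So $\Delta_T(w)$ is nondecreasing in $T$. For fixed $T>0$, (15) then implies $\sum_{j\ge0}\Delta_T(\varphi_{jT}w)<\infty$ almost everywhere. By Poincaré recurrence, $\Delta_T=0$ almost everywhere, and hence everywhere.

Therefore $P$ preserves distances. Its image is closed by completeness and open by invariance of domain. So $P$ is onto, and it is a Riemannian isometry by the Myers–Steenrod theorem. ∎

**Proof of Theorem 1.** Choose $\delta=\delta(n,b)$ as in case (A). By Proposition 12(1), there is $\varepsilon=\varepsilon(n,b)$ for which $|d-d_1|\le\delta$. Then $\phi=\mathrm{id}$ satisfies (2), and (13) holds. Theorem 5 and Proposition 13 give an equivariant isometry $Y\to X$. It descends to $M$, and the geodesic homotopy joins it to the identity. ∎

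**Proof of Theorem 2.** Under either assumption, $Y$ is Gromov hyperbolic and has no conjugate points. Proposition 10 gives (13) and a map $\phi$ with $\delta=\log2$. Apply Theorem 5 in case (B), and then Proposition 13. ∎

**Proof of Theorem 3.** Use Proposition 10(2) with case (B), or Proposition 12(2) with case (A). Theorem 5 gives a Lipschitz map $P:(M,g)\to(M,g_0)$ with $|dP|^2\le n$. It is homotopic to the identity, and so it is onto. By the area formula and the arithmetic–geometric mean inequality,
$$\operatorname{vol}g_0\le\int_M|\det dP|\,d\mathrm{vol}_g\le\operatorname{vol}g.$$

Suppose equality holds. Then $dP$ is a linear isometry almost everywhere, and almost every point has exactly one preimage. So $P$ is $1$-Lipschitz and measure preserving.

Fix $\eta>0$ with $(1+\eta)^n<2$. If $d_g(y,y')\ge2r$ and $d_{g_0}(Py,Py')\le\eta r$, then $P$ maps two disjoint balls of radius $r$ into one ball of radius $(1+\eta)r$. Comparing volumes, this is impossible for all $r$ below a threshold independent of $y$ and $y'$.

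Hence $P$ is injective and $P^{-1}$ is locally Lipschitz. The differential of $P^{-1}$ is a linear isometry almost everywhere, so $P^{-1}$ is $1$-Lipschitz too. Thus $P$ is an isometry. ∎

**Proof of Corollary 4.** Suppose that $g_1,g_2,\dots$ are pairwise non-isometric $b$-pinched metrics with the same marked length spectrum. They have the same systole, and so the same injectivity radius. Proposition 10(2) gives surjections $(M,g_1)\to(M,g_i)$ that increase distances by at most $\log2$. So the diameters are bounded.

By Cheeger–Gromov compactness [Pe], after passing to a subsequence there are diffeomorphisms $\psi_i$ such that $\psi_i^*g_i$ converges uniformly to a continuous metric. The group $\operatorname{Out}(\pi_1M)$ is finite for closed negatively curved manifolds of dimension at least three [Gr]. So we may assume that all the $\psi_i$ induce the same outer automorphism. The metrics $\psi_i^*g_i$ then have the same marked length spectrum, and for large indices they contradict Theorem 1. ∎
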